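\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{{\rm d}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{OP}[theorem]{Open Problem}
\numberwithin{equation}{section}
\title[Jordan curves in level sets]{Jordan curves in the level sets of the Brownian sheet, nonlinear parabolic SPDEs and the open KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

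\begin{abstract}
We prove that, almost surely, every level set of the Brownian sheet contains a Jordan curve. This answers a question left open by Dalang and Mountford. We show further that every continuum in every level set is locally connected, and that all but countably many components of the level sets are points, Jordan curves or topological lines. Level arcs admit H\"older parametrizations of every order below the reciprocal of their Minkowski dimension. The same description holds for fractional Brownian fields and sheets, nonlinear stochastic heat equations, and the open KPZ equation. The proofs apply the test functions behind strong local non-determinism to connectivity events, and reach the non-Gaussian equations by linearization.
\end{abstract}

\maketitle

\section{Introduction}

Let $O\subset\R^2$ be open and let $X=\{X(z)\}_{z\in O}$ be a real-valued, continuous, centered Gaussian field. We have three examples in mind, each with a pair of exponents $H_1,H_2\in(0,1)$:
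\begin{itemize}
\item[(S)] The fractional Brownian sheet on $O=(0,\infty)^2$, with covariance
\[
\E[X(y)X(z)]=\prod_{i=1}^2\tfrac12\big(y_i^{2H_i}+z_i^{2H_i}-|y_i-z_i|^{2H_i}\big).
\]
The case $H_1=H_2=1/2$ is the \emph{Brownian sheet} $W$.
\item[(F)] The fractional Brownian field on $O=\R^2\setminus\{0\}$, with $X(0)=0$ and $\E|X(y)-X(z)|^2=|y-z|^{2H}$. Here $H_1=H_2=H$.
\item[(H)] The mild solution $w$ of $\partial_tw=\frac12\partial_x^2w+\xi$ on $O=(0,\infty)\times(0,L)$, where $\xi$ is space-time white noise, $w(0,\cdot)=0$, and the boundary condition is of Dirichlet, Neumann or Robin type. Here $(H_1,H_2)=(1/4,1/2)$.
\end{itemize}
For a continuous function $F$ on an open set $U$, a \emph{contour} at level $\ell$ is a connected component of $\{F=\ell\}$. An upward (downward) \emph{bubble} is a component of $\{F>\ell\}$ (of $\{F<\ell\}$). We call a contour \emph{regular} if it is a point, a Jordan curve, or a closed subset of $U$ homeomorphic to $\R$.

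The study of the contours of $W$ was begun by Kendall \cite{Kendall}, who showed that the contour through a fixed point is a.s.\ that point alone. It was continued by Dalang and Walsh \cite{DW}. Nontrivial contours must exist, since something has to separate the upward bubbles from the downward ones. However, a continuum can separate the plane without containing any arc, as the pseudo-circle does. Whether a level set of $W$ contains a Jordan arc is a question left open in the work of Dalang and Mountford \cite{DM96,DM01}; see also the survey \cite{Dalang}. The same question arises for (F), whose contours are Mandelbrot's coastlines \cite{Mandelbrot} and are treated as loops in the physics literature \cite{KH}.

The aim of this paper is to answer this question for all of the above fields and for nonlinear SPDEs.

Put $Q=H_1^{-1}+H_2^{-1}$ and
\[
\rho(y,z)=\max_{i=1,2}|y_i-z_i|^{H_i},\qquad B(z,r)=\{y\in\R^2:\rho(y,z)\le r\}.
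\]
Balls, distances and diameters refer to the metric $\rho$. Note that balls are rectangles. The following is assumed throughout, and is verified for (S), (F) and (H) in Lemma \ref{lem:test}.

\begin{assumption}\label{A}
For each compact rectangle $I\subset O$ there are $C,r_I>0$ such that:
\begin{itemize}
\item[(A1)] $\|X(y)-X(z)\|_2\le C\rho(y,z)$ for all $y,z\in I$.
\item[(A2)] For all $z\in I$, $r\le r_I$, $i\in\{1,2\}$ and $\phi\in C^\infty(\R)$ with $\|\phi\|_{C^2}<\infty$, there is a centered random variable $\eta$, jointly Gaussian with $X$, such that $\|\eta\|_2\le C\|\phi\|_{C^2}$ and
\[
\E[\eta X(y)]=r\,\phi\big(r^{-1/H_i}(y_i-z_i)\big)\qquad\text{for all }y\in B(z,r).
\]
\end{itemize}
\end{assumption}

After an orthogonal projection, we may and do take $\eta$ in the closed linear span of $X$.

\subsection{Main results}

We state the answer for the Brownian sheet first.

\begin{theorem}[Jordan curves for the Brownian sheet]\label{th:sheet}
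Almost surely, for every $\ell\in\R$, the set $\{z\in(0,\infty)^2:W(z)=\ell\}$ contains a Jordan curve. Moreover, for each fixed $\ell$, almost surely:
\begin{enumerate}
\item every contour at level $\ell$ is regular;
\item for every $\kappa<2/3$, each arc in the level set has a parametrization that is $\kappa$-H\"older for the Euclidean metric;
\item distinct upward bubbles have no common boundary point in $(0,\infty)^2$.
\end{enumerate}
\end{theorem}

The closest earlier result is \cite{DM01}, where a Jordan curve is constructed explicitly in the boundary of each bubble of additive Brownian motion $B_1(s)-B_2(t)$. For the sheet itself, Dalang and Mountford proved that level arcs, if there are any, are nowhere differentiable \cite{DM96}, and they computed the Hausdorff dimension of bubble boundaries \cite{DM21}. We know of no earlier proof that level arcs exist for any of (S), (F) or (H).

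Theorem \ref{th:sheet} comes from results that apply to $X$ and to every function whose increments are, to first order, a multiple of those of $X$.

\begin{definition}\label{def:tangent}
Fix a sample function of $X$ and an open set $U\subset O$. A continuous function $F:U\to\R$ is \emph{tangent to $X$} if, for every compact rectangle $I\subset U$, there are $\zeta>1$, $C\ge1$ and $a:I\to\R$ with $C^{-1}\le|a|\le C$ such that
\begin{equation}\label{tangent}
|F(y)-F(z)-a(z)(X(y)-X(z))|\le C\rho(y,z)^\zeta\qquad\text{for all }y,z\in I.
\end{equation}
\end{definition}

Clearly $X$ is tangent to itself, and $-F$ is tangent to $X$ whenever $F$ is. \emph{The next three theorems hold on a single event of probability one, for all $U$ and all $F:U\to\R$ tangent to $X$.} The first is the main estimate.

\begin{theorem}[Access to high points]\label{th:access}
For every compact rectangle $J\subset U$ and $\varepsilon>0$ there is $r_0>0$ with the following property. If $r<r_0$, $\ell\in\R$, and $K\subset J\cap\{F\ge\ell\}$ is a continuum with $\diam K\ge r$, then there is a connected set $V\subset\{F>\ell\}$ such that
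\[
\overline V\cap K\ne\varnothing,\qquad \diam V\le r,\qquad F(p)\ge\ell+r^{1+\varepsilon}\ \text{ for some }p\in V.
\]
\end{theorem}

If $K$ is a path inside a bubble, then $V$ lies in that bubble. Hence the bubbles in $J$ of diameter $r$ have height $r^{1+o(1)}$, uniformly over all levels; the upper bound here is H\"older continuity. In particular, the exponent $1$ is optimal.

\begin{theorem}[Number of crossings]\label{th:cross}
For every compact rectangle $J\subset U$ and $\varepsilon>0$ there is $r_0>0$ such that, for all $r<r_0$, $z\in J$ and $\ell\in\R$, the set $\{F=\ell\}$ contains at most $r^{-\varepsilon}$ pairwise disjoint continua that meet $B(z,r)$ and have diameter at least $r$.
\end{theorem}

\begin{theorem}[Structure of contours]\label{th:structure}
\leavevmode
\begin{enumerate}
\item Every continuum in a level set of $F$ is locally connected and arcwise connected.
\item If $F-\ell$ takes both signs on a compact rectangle $J\subset U$, then $J\cap\{F=\ell\}$ contains an arc. Every bubble with compact closure in $U$ is surrounded by a Jordan curve contained in its boundary.
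\item Among the contours at all levels, at most countably many are not regular.
\item Let $\Gamma$ be an arc or a Jordan curve in a level set, and let $D$ be its upper Minkowski dimension for $\rho$. For every $\kappa<1/D$, $\Gamma$ has a parametrization that is $\kappa$-H\"older for $\rho$.
\end{enumerate}
\end{theorem}

The range in (4) is optimal up to its endpoint, because a $\kappa$-H\"older curve has dimension at most $1/\kappa$. For $X$ itself, the exceptional contours avoid any given level.

\begin{corollary}[A fixed level]\label{cor:fixed}
Fix $\ell\in\R$. Almost surely, every contour of $X$ at level $\ell$ is regular, and $D\le Q-1$ for every arc or Jordan curve in $\{X=\ell\}$. If $O$ is homeomorphic to $\R^2$, then almost surely distinct upward bubbles at level $\ell$ have no common boundary point in $O$.
\end{corollary}

For (F), this gives Euclidean H\"older parametrizations of every order below $1/(2-H)$. We do not determine $D$.

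\begin{OP}
Do the nontrivial contours of (F) have Euclidean dimension $(3-H)/2$, as predicted by Kondev and Henley \cite{KH}?
\end{OP}

\subsection{Nonlinear SPDEs and the open KPZ equation}

Let $b,\sigma:\R\to\R$ be Lipschitz and let $u_0\in C([0,L])$ be non-random. Let $u$ be the mild solution of
\begin{equation}\label{she}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\xi\quad\text{on }O=(0,\infty)\times(0,L),\qquad u(0,\cdot)=u_0,
\end{equation}
with a Dirichlet, Neumann or Robin boundary condition. In the Robin case with $L=1$, $b=0$, $\sigma(u)=u$ and $u_0>0$, the function $h=\log u$ is the Hopf--Cole solution of the open KPZ equation $\partial_th=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\xi$; see \cite{CS}.

\begin{theorem}\label{th:spde}
Almost surely, the conclusions of Theorems \ref{th:access}--\ref{th:structure} hold for $F=u$ on $U=\{z\in O:\sigma(u(z))\ne0\}$, and for $F=h$ on $U=(0,\infty)\times(0,1)$.
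\end{theorem}

The set $U$ contains the whole level set $O\cap\{u=\ell\}$ whenever $\sigma(\ell)\neq0$.

\begin{question}
Fix $\ell$ with $\sigma(\ell)\ne0$. Are all contours of $u$ at level $\ell$ regular a.s.?
\end{question}

\subsection{Proof ideas and contributions}

We start from the method by which Hu and Lee \cite{HL} found the moduli of continuity of \eqref{she}. They prove strong local non-determinism (SLND) for $w$ by pairing it with rescaled test functions adapted to the equation. They then pass to $u$ through a linearization with error $\rho^\zeta$, where $\zeta>1$. Test-function proofs of SLND go back to \cite{Pitt,CD}, and the linearization builds on \cite{FKM}.

The test-function estimate says that a smooth profile of height $r$ on a ball of radius $r$ has bounded Cameron--Martin norm. This is (A2). In \cite{HL} the estimate bounds a conditional variance. We use it in two ways to control connectivity.

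The obstacle to local connectedness is an infinite family of long components of $\{X>\ell\}$ with vanishing heights. To exclude a long, low component, we add to $X$ a staircase with small, steep, randomly placed steps. If the component already extends past a step, then adding the step makes it high. If it ends before the step, then the step has no effect. So it can be long and low only if each step falls almost exactly where the component previously ended (Lemma \ref{lem:stair}). This is the main new argument. It uses no Markov property and no correlation inequality.

The staircase handles polynomially many levels at each scale. To handle all levels, and to absorb the linearization error, we must control the places where a small change of level alters connectivity. The second use of (A2) is an SLND estimate for the levels at which such changes occur (Lemma \ref{lem:slnd}). It shows that these places are too sparse to cover a continuum. From a point that avoids them, we can climb through the scales to a high point.

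Several ingredients are borrowed. Cameron--Martin shifts and threshold levels are familiar in the percolation of smooth Gaussian fields; see \cite{MRV}. Lemma \ref{lem:avoid} is a multiscale sparsity argument of the kind used by G\'acs \cite{Gacs}. The passage from crossing counts to H\"older parametrizations is due to Aizenman and Burchard \cite{AB}. Moore's triod theorem is applied to level sets of Lipschitz maps in \cite{ABC}.

\subsection{An outline of the paper}

Section \ref{s:pre} recalls facts on Gaussian measures and plane topology. Section \ref{s:G} contains all the probability estimates. Section \ref{s:lin} transfers them to tangent functions. Section \ref{s:pf} proves the main results, and Section \ref{s:spde} proves Theorem \ref{th:spde}.

\subsection{Notations}

Rectangles have sides parallel to the axes. A continuum is a nonempty compact connected set. An arc, a Jordan curve and a triod are homeomorphic images of $[0,1]$, of the circle and of the letter Y, respectively. We write $\|\cdot\|_2$ for the $L^2(\P)$-norm, $\|\phi\|_{C^2}$ for the largest supremum norm of the derivatives of $\phi$ of order $0$, $1$ and $2$, and $f\lesssim g$ for $f\le Cg$. Finally, $r_n=2^{-n}$ for $n\ge1$.

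\section{Preliminaries}\label{s:pre}

By (A1) and Kolmogorov's theorem, a.s.\ $X$ is locally H\"older continuous for $\rho$ of every order below $1$. By \eqref{tangent}, so is every function tangent to $X$.

Let $\eta$ be in the closed linear span of $X$ and put $g(y)=\E[\eta X(y)]$. By the Cameron--Martin theorem, the law of $X+g$ has density $\Lambda=\exp(\eta-\frac12\|\eta\|_2^2)$ with respect to the law of $X$. Since $\E\Lambda^{-1}=\exp(\|\eta\|_2^2)$, the Cauchy--Schwarz inequality gives, for every measurable set $\mathcal A$,
\begin{equation}\label{CM}
\P\{X\in\mathcal A\}^2\le \exp(\|\eta\|_2^2)\,\P\{X+g\in\mathcal A\}.
\end{equation}

Let $f$ be continuous on $B(q,r)$. Denote by $\mathcal C_f(q,r,\ell)$ the component of $q$ in $B(q,r)\cap\{f>\ell\}$, which is empty if $f(q)\le\ell$. It is path connected. Define the \emph{escape level}
\[
e_f(q,r)=\sup_\pi\,\min_{y\in\pi}f(y),
\]
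where $\pi$ runs over the paths in $B(q,r)$ from $q$ to $\partial B(q,r)$. Then $e_f(q,r)>\ell$ if and only if $\mathcal C_f(q,r,\ell)$ meets $\partial B(q,r)$. Moreover,
\begin{equation}\label{escape}
e_{af+c}=a\,e_f+c\quad(a>0,\ c\in\R),\qquad |e_f(q,r)-e_g(q,r)|\le\sup_{B(q,r)}|f-g|.
\end{equation}

Besides the Jordan--Schoenflies theorem, we use the following classical facts.
\begin{itemize}
\item[(T1)] Let $M$ be connected and closed in an open set $U$, and let $B\subset U$ be a compact rectangle with $M\not\subset B$. Then each component of $M\cap B$ meets $\partial B$. Also, a continuum that meets both edges of a closed strip has a subcontinuum in the strip that meets both edges. See \cite[Ch.~V]{Nadler}.
\item[(T2)] A continuum in which every point has arbitrarily small connected neighborhoods is locally connected and arcwise connected. If it also has more than one point and contains no triod, then it is an arc or a Jordan curve. See \cite[Chs.~V, VIII]{Nadler}.
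\item[(T3)] In the plane, or in a compact rectangle, a closed set that separates two points has a component that separates them. A locally connected continuum that separates two points of the plane contains a Jordan curve that separates them. See \cite[\S\S57, 61]{Kuratowski}.
\item[(T4)] Any family of pairwise disjoint triods in the plane is countable \cite{Moore}.
\end{itemize}

\begin{lemma}\label{lem:three}
If three disjoint continua lie in a closed strip $\Sigma$ and each meets both edges, then one of them separates the other two in $\Sigma$.
\end{lemma}

\begin{proof}
Take $\Sigma$ vertical. Choose disjoint, connected, relatively open neighborhoods $N_j\subset\Sigma$ of the continua $K_j$, and in each $N_j$ a polygonal cross-cut $\pi_j$ of $\Sigma$. Label the cross-cuts from bottom to top. Since $N_2$ misses $\pi_1$ and $\pi_3$, the set $K_2$ lies between them. Hence, in $\Sigma\setminus K_2$, the set $K_1$ is connected through $N_1$ to all points far below, and $K_3$ is connected to all points far above. Every path in $\Sigma$ from far below to far above meets $K_2$, for otherwise it would miss a cross-cut drawn close to $K_2$.
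\end{proof}

\section{The Gaussian case}\label{s:G}

Fix a smooth function $\theta:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

\subsection{Test functions}

\begin{lemma}\label{lem:test}
The fields {\rm(S)}, {\rm(F)} and {\rm(H)} satisfy Assumption \ref{A}.
\end{lemma}

\begin{proof}
Condition (A1) is standard; for (H) see \cite[Lemma 3.4]{HL}. For (A2), put
\[
\Phi(v)=\phi(v_i)\theta(v_1)\theta(v_2),\qquad
\psi(y)=r\,\Phi\big(r^{-1/H_1}(y_1-z_1),\,r^{-1/H_2}(y_2-z_2)\big).
\]
If $r_I$ is small, then $\psi\in C_c^\infty(O)$, and $\psi$ has the required form on $B(z,r)$.

{\bf Case (H).} The function $\psi$ vanishes near $t=0$ and satisfies each of the boundary conditions. By Duhamel's formula, it is therefore the space-time convolution of the heat kernel with $\Psi=(\partial_t-\frac12\partial_x^2)\psi$. Thus $\eta=\int\Psi\,\d\xi$ satisfies $\E[\eta w(y)]=\psi(y)$. Since $|\Psi|\lesssim r^{-3}\|\phi\|_{C^2}$ and the support of $\Psi$ has area $\lesssim r^6$, we get $\|\eta\|_2\lesssim\|\phi\|_{C^2}$.

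{\bf Case (F).} A fractional Brownian field on $\R^d$ has spectral density $c|\omega|^{-2H-d}$. If $\psi\in C_c^\infty(\R^d\setminus\{0\})$, then $\psi(y)=(2\pi)^{-d}\int({\rm e}^{{\rm i}y\cdot\omega}-1)\hat\psi(\omega)\,\d\omega$. The spectral representation then gives $\eta$ with $\E[\eta X(y)]=\psi(y)$ and
\begin{equation}\label{sobolev}
\|\eta\|_2^2=c'\int_{\R^d}|\hat\psi(\omega)|^2|\omega|^{2H+d}\,\d\omega.
\end{equation}
By scaling, this integral is unchanged when $\psi$ is replaced by $\Phi$. As $2H+d\le4$ for $d\le2$, it is $\lesssim\|\phi\|_{C^2}^2$.

{\bf Case (S).} Say $i=1$. The Cameron--Martin space of $X$ is the Hilbert tensor product of those of two fractional Brownian motions. Let $\psi_1(s)=r\,(\phi\theta)(r^{-1/H_1}(s-z_1))$. Let $\psi_2\in C_c^\infty(0,\infty)$ be a fixed function equal to $1$ near the second projection of $I$. By \eqref{sobolev} with $d=1$, the function $\psi_1\otimes\psi_2$ has Cameron--Martin norm $\lesssim\|\phi\|_{C^2}$. It has the required form on $B(z,r)$.
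\end{proof}

For the rest of this section, $I\subset O$ is a fixed compact rectangle.

\subsection{Long components of small height}

\begin{lemma}\label{lem:stair}
For every integer $k\ge1$ there is $C_k$ such that
\[
\P\Big\{e_X(q,r)>\ell\ \text{ and }\ X\le\ell+\lambda r\text{ on }\mathcal C_X(q,r,\ell)\Big\}\le C_k\lambda^{k/4}
\]
for all $q\in I$, $r\le r_I$, $\ell\in\R$ and $\lambda\in(0,1)$.
\end{lemma}

\begin{proof}
For $v\in[-1,1]^2$ put
\[
\tilde X(v)=r^{-1}\big[X(q_1+r^{1/H_1}v_1,\,q_2+r^{1/H_2}v_2)-\ell\big].
\]
Let $\mathcal A$ be the set of $f\in C([-1,1]^2)$ such that the component of $0$ in $\{f>0\}$ meets the side $\{v_1=1\}$, and $f\le\lambda$ on that component. The first condition is open and the supremum over the component is lower semicontinuous in $f$, so $\mathcal A$ is Borel. The other three sides are treated in the same way, so it suffices to bound $\P\{\tilde X\in\mathcal A\}$.

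Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Let $\tau_1,\dots,\tau_k$ be independent of each other and of $X$, with $\tau_j$ uniform on $(\frac{j-1}k,\frac jk)$. Define the staircases
\[
g_j(v)=\lambda\sum_{i=1}^j\chi\Big(\frac{v_1-\tau_i}{\sqrt\lambda}\Big),\qquad0\le j\le k.
\]
We claim that, for every deterministic $f\in C([-1,1]^2)$,
\begin{equation}\label{stair}
\P\{f+g_k\in\mathcal A\}\le(k\sqrt\lambda)^k.
\end{equation}
Since $g_k(0)=0$, we may assume $f(0)>0$. Let $\mathcal C_j$ be the component of $0$ in $\{f+g_j>0\}$, and let $R_j=\sup\{v_1:v\in\mathcal C_j\}$. Then $\mathcal C_j\subset\mathcal C_k$, and $R_j$ is a lower semicontinuous function of $\tau_1,\dots,\tau_j$ alone.

Suppose that $f+g_k\in\mathcal A$, and let $0\le j<k$. Take a path in $\mathcal C_k$ from $0$ to $\{v_1=1\}$, and stop it when it first meets $\{v_1=\tau_{j+1}\}$. On the stopped path $g_k=g_j$, so this path lies in $\mathcal C_j$. Hence $R_j\ge\tau_{j+1}$. On the other hand, a point $v\in\mathcal C_j$ with $v_1\ge\tau_{j+1}+\sqrt\lambda$ would satisfy
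\[
(f+g_k)(v)\ge(f+g_j)(v)+\lambda>\lambda,
\]
which is impossible because $v\in\mathcal C_k$. We conclude that
\[
\tau_{j+1}\in[R_j-\sqrt\lambda,\,R_j]\qquad\text{for all }0\le j<k.
\]
Given $\tau_1,\dots,\tau_j$, this condition on $\tau_{j+1}$ has probability at most $k\sqrt\lambda$. This proves \eqref{stair}.

The function $g_k$ depends only on $v_1$, and $\|g_k\|_{C^2}\lesssim k$ uniformly in $\lambda$ and $\tau$. For each value of $\tau$, (A2) and \eqref{CM} give
\[
\P\{\tilde X\in\mathcal A\}^2\le\exp(Ck^2)\,\P\{\tilde X+g_k\in\mathcal A\mid\tau\}.
\]
Average over $\tau$ and apply \eqref{stair} conditionally on $X$. The resulting bound is $\exp(Ck^2)k^k\lambda^{k/2}$, and the lemma follows.
\end{proof}

\subsection{Strong local non-determinism for escape levels}

\begin{lemma}\label{lem:slnd}
There is $C$ with the following property. Let $z\in I$ and $r\le R\le r_I$, and let $B(q^1,r),\dots,B(q^m,r)\subset B(z,R)$. Suppose that, for some $i\in\{1,2\}$, we have $|q^j_i-q^k_i|^{H_i}>4r$ whenever $j\ne k$. Then, for all $\ell\in\R$ and $\delta>0$,
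\[
\P\Big\{\max_{1\le j\le m}|e_X(q^j,r)-\ell|\le\delta\Big\}\le\Big[\frac{C\delta}{r}\Big(\frac Rr\Big)^{2Q}\Big]^m.
\]
\end{lemma}

\begin{proof}
Let $g_j(y)=R\,\theta(r^{-1/H_i}(y_i-q_i^j))$. This function equals $R$ on $B(q^j,r)$ and $0$ on the other $m-1$ balls. By (A2) applied on $B(z,R)$, there are $\eta_j$ with $\E[\eta_jX(y)]=g_j(y)$ on $B(z,R)$ and $\|\eta_j\|_2\lesssim(R/r)^{2Q}$.

The $g_j$ are linearly independent, so the covariance matrix $A$ of $\eta=(\eta_1,\dots,\eta_m)$ is invertible. Put $N=A^{-1}\eta$. Gaussian regression gives $X=X'+\sum_jN_jg_j$ on $B(z,R)$, with $X'$ independent of $N$. By \eqref{escape},
\[
e_X(q^j,r)=e_{X'}(q^j,r)+RN_j.
\]
Given $X'$, the event in the lemma therefore confines $N$ to a cube of side $2\delta/R\le2\delta/r$. The vector $N$ has covariance $A^{-1}$, so its density is at most $(\det A)^{1/2}$. By Hadamard's inequality, this is at most $\prod_j\|\eta_j\|_2$.
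\end{proof}

\subsection{Almost sure bounds}

For $\gamma\in(0,1)$ define the grid
\[
G_n=r_n^{(1+2\gamma)/H_1}\Z\times r_n^{(1+2\gamma)/H_2}\Z.
\]
Every point of the plane is within distance $r_n^{1+2\gamma}$ of $G_n$.

\begin{proposition}\label{pr:as}
Let $1<\alpha<2$ and $0<5Q\gamma<\alpha-1$. There is an integer $M$ such that a.s., for all large $n$ and all $\ell\in\R$, the following hold with $r=r_n$.
\begin{enumerate}
\item If $q\in G_n\cap I$ and $e_X(q,r)>\ell+r^2$, then $X>\ell+r^{1+\gamma/2}$ at some point of $\mathcal C_X(q,r,\ell)$.
\item For each $z\in I$, the points $q\in G_n\cap I\cap B(z,r^{1-\gamma})$ with $|e_X(q,r)-\ell|\le r^\alpha$ can be covered by $M$ balls of radius $4r$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $n$ we have $|X|<r^{-1}-2$ on a fixed neighborhood of $I$. Both assertions are then trivial unless $|\ell|\le r^{-1}-1$. Let $\mathcal L_n=r^2\Z\cap[-r^{-1},r^{-1}]$. For each remaining $\ell$, choose $\ell'\in\mathcal L_n\cap[\ell,\ell+r^2]$. There are $\lesssim r^{-3Q-3}$ pairs in $(G_n\cap I)\times\mathcal L_n$.

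(1) Apply Lemma \ref{lem:stair} with $\lambda=r^{\gamma/2}$ and $k\gamma/8>3Q+4$. By the Borel--Cantelli lemma, for large $n$ the event in that lemma occurs for none of these pairs. If $e_X(q,r)>\ell+r^2$, then $e_X(q,r)>\ell'$. Hence $X>\ell'+r^{1+\gamma/2}$ somewhere on $\mathcal C_X(q,r,\ell')\subset\mathcal C_X(q,r,\ell)$.

(2) Let $E_n$ be the event that there are $\ell'\in\mathcal L_n$ and $q^1,\dots,q^m\in G_n\cap I$ such that
\begin{itemize}
\item all $q^j$ lie in $B(q^1,2r^{1-\gamma})$;
\item the $q^j$ are separated in one coordinate as in Lemma \ref{lem:slnd};
\item $|e_X(q^j,r)-\ell'|\le2r^\alpha$ for all $j$.
\end{itemize}
Given $q^1$, each other point has $\lesssim r^{-3Q\gamma}$ possible positions. Lemma \ref{lem:slnd} with $R=3r^{1-\gamma}$ gives
\[
\P(E_n)\le C_m\,r^{-3Q-3}\,r^{(\alpha-1-5Q\gamma)m}.
\]
Fix $m$ so large that this is summable in $n$. Then a.s.\ $E_n$ fails for large $n$. For such $n$, consider the set of points in (2). In each coordinate, a maximal subset that is separated in that coordinate has fewer than $m$ elements. Taking products of the two coordinates, we cover the set by $M=m^2$ balls of radius $4r$.
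\end{proof}

\section{Linearization}\label{s:lin}

Let $\Omega_0$ be the event that $X$ is locally H\"older of every order below $1$, and that the conclusion of Proposition \ref{pr:as} holds for both $X$ and $-X$, for all admissible rational $\alpha,\gamma$ and all rectangles $I$ with rational vertices. Then $\P(\Omega_0)=1$. This section and the proofs of Theorems \ref{th:access}--\ref{th:structure} are deterministic arguments on $\Omega_0$.

\subsection{Transfer to tangent functions}

Let $F:U\to\R$ be tangent to $X$, and let $I\subset U$ be a compact rectangle with rational vertices. Let $\zeta$ be the exponent in \eqref{tangent} for a rectangle in $U$ whose interior contains $I$. We may assume $\zeta\le2$. Fix rational numbers with
\begin{equation}\label{param}
1<\alpha<\beta<\zeta,\qquad0<5Q\gamma<\alpha-1,\qquad\zeta(1-\gamma)>\alpha.
\end{equation}
Here $\gamma$ can be taken as small as we wish. The nearly critical points at scale $r_n$ are
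\[
P_n(\ell)=\big\{q\in G_n\cap I:|e_F(q,r_n)-\ell|\le2r_n^\beta\big\}.
\]

\begin{lemma}\label{lem:transfer}
For all large $n$ and all $\ell\in\R$, the following hold with $r=r_n$.
\begin{enumerate}
\item If $q\in G_n\cap I$ and $e_F(q,r)>\ell+2r^\beta$, then some path in $B(q,2r)\cap\{F>\ell+r^\beta\}$ joins $q$ to a point $q'\in G_{n-1}$ with $F(q')>\ell+r^{1+\gamma}$.
\item For each $z\in I$, the set $P_n(\ell)\cap B(z,r^{1-\gamma})$ can be covered by $M$ balls of radius $4r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{tangent}, there are $Y\in\{X,-X\}$, $a\in[C^{-1},C]$ and $c\in\R$ such that $|F-c-aY|\le\delta:=Cr^\zeta$ on $B(q,r)$. Put $\ell^*=(\ell+r^\beta+\delta-c)/a$, so that
\begin{equation}\label{compare}
F\ge\ell+r^\beta+a(Y-\ell^*)\qquad\text{on }B(q,r).
\end{equation}
By \eqref{escape} and \eqref{param}, for large $n$,
\[
e_Y(q,r)>\ell^*+(r^\beta-2\delta)/a>\ell^*+r^2.
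\]
Proposition \ref{pr:as}(1) and \eqref{compare} now give a path in $B(q,r)\cap\{F>\ell+r^\beta\}$ from $q$ to a point $p$ with
\[
F(p)>\ell+r^\beta+ar^{1+\gamma/2}\ge\ell+r^\beta+2r^{1+\gamma}.
\]
Extend this path by a segment to a point $q'\in G_{n-1}$ with $\rho(p,q')\le(2r)^{1+2\gamma}\le r$. By H\"older continuity, $|F-F(p)|\le r^{1+\gamma}$ on the segment when $n$ is large.

(2) On $B(z,2r^{1-\gamma})$ we have $|F-c-aY|\lesssim r^{\zeta(1-\gamma)}$, with $Y,a,c$ now depending on $z$. By \eqref{escape}, every $q\in P_n(\ell)\cap B(z,r^{1-\gamma})$ satisfies
\[
|e_Y(q,r)-(\ell-c)/a|\lesssim r^\beta+r^{\zeta(1-\gamma)}=o(r^\alpha).
\]
Apply Proposition \ref{pr:as}(2) to $Y$ at level $(\ell-c)/a$.
\end{proof}

\subsection{Avoiding the nearly critical points}

\begin{lemma}\label{lem:avoid}
For all large $n_0$, all $\ell\in\R$, and every continuum $K\subset I$ with $\diam K\ge2r_{n_0}^{1-\gamma/2}$, there is $z\in K$ such that
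\[
B(z,2r_n)\cap P_n(\ell)=\varnothing\qquad\text{for all }n\ge n_0.
\]
\end{lemma}

\begin{proof}
Put $s_0=r_{n_0}$, $s_{j+1}=s_j^{1+\gamma/2}$ and $d_j=s_j^{1-\gamma/2}$. Let $\mathcal U_j$ be the union of the balls $B(q,2r_n)$ with $q\in P_n(\ell)$ and $s_{j+1}<r_n\le s_j$. We must find a point of $K$ outside $\bigcup_{j\ge0}\mathcal U_j$. The inequalities below hold for all $j$ once $n_0$ is large, independently of $\ell$ and $K$.

For each $n$ that contributes to $\mathcal U_j$, we have $2r_n\le d_j$ and
\[
r_n^{1-\gamma}>s_{j+1}^{1-\gamma}=d_js_j^{-\gamma^2/2}\ge2d_j.
\]
Let $y\in K$. By Lemma \ref{lem:transfer}(2), the set $\mathcal U_j\cap B(y,d_j)$ is covered by $k_j\lesssim\log(1/s_j)$ balls of radius $6s_j$. The function $\rho(y,\cdot)$ maps each of these balls into an interval of length $12s_j$. Hence $[0,d_j]$ contains an open interval that misses all these images and has length at least
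\[
\frac{d_j-12k_js_j}{k_j+1}>2d_{j+1}.
\]
The inequality holds because $s_j/d_j$ and $d_{j+1}/d_j$ are fixed positive powers of $s_j$. Let $t$ be the midpoint of this interval. Since $K$ is connected and $\diam K\ge2d_j$, there is $y'\in K$ with $\rho(y,y')=t$. By the triangle inequality,
\[
B(y',d_{j+1})\subset B(y,d_j)\setminus\mathcal U_j.
\]
Iterating from $j=0$ produces nested closed balls with centers in $K$ and radii tending to $0$. Their common point is the required $z$.
\end{proof}

\section{Proofs of the main results}\label{s:pf}

\subsection{Proof of Theorem \ref{th:access}}

\begin{proof}
Choose $I$ as in Section \ref{s:lin} with $J$ in its interior. Choose $\gamma$ in \eqref{param} so that $(1+\gamma)/(1-\gamma/2)<1+\varepsilon$. Given a small $r$, let $R=r_{n_0}$ be the largest dyadic number with $2R^{1-\gamma/2}\le r$. If $r_0$ is small, then $16R\le r$ and $R^{1+\gamma}\ge r^{1+\varepsilon}$.

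Fix an integer $j\ge n_0$ and put $\ell_j=\ell-1/j$, so that $K\subset\{F>\ell_j\}$. Let $\mathcal D$ be the component of the open set $\{F>\ell_j\}$ that contains $K$. Let $z\in K$ be given by Lemma \ref{lem:avoid} at level $\ell_j$. Since $\mathcal D$ is open, there are $N\ge j$ and $q_N\in G_N\cap\mathcal D\cap B(z,2r_N)$.

Suppose that $n_0\le n\le N$ and that we have found
\[
q_n\in G_n\cap\mathcal D\cap B(z,2r_n).
\]
Then $q_n\in I$. The set $\mathcal D$ is path connected and has diameter greater than $2r_n$, so $e_F(q_n,r_n)>\ell_j$. By the choice of $z$ we have $q_n\notin P_n(\ell_j)$, and therefore $e_F(q_n,r_n)>\ell_j+2r_n^\beta$. Lemma \ref{lem:transfer}(1) gives $q_{n-1}\in G_{n-1}$ with $F(q_{n-1})>\ell_j+r_n^{1+\gamma}$, and a path $\pi_n$ from $q_n$ to $q_{n-1}$ with
\begin{equation}\label{climb}
\pi_n\subset B(z,4r_n)\cap\{F>\ell_j+r_n^\beta\}.
\end{equation}
In particular $q_{n-1}\in\mathcal D\cap B(z,2r_{n-1})$, so the construction continues. It ends at a point $p=q_{n_0-1}\in B(z,4R)$ with $F(p)>\ell_j+R^{1+\gamma}$.

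All these objects depend on $j$. However, $p$ belongs to the finite set $G_{n_0-1}\cap I$, so the same $p$ occurs for infinitely many $j$. This point satisfies $F(p)\ge\ell+R^{1+\gamma}$. Let $V$ be the component of $p$ in $B(p,8R)\cap\{F>\ell\}$. Then $\diam V\le r$.

Given $n\ge n_0$, choose one of these $j$ with $j\ge n$ and $1/j<r_n^\beta$. By \eqref{climb}, the paths $\pi_{n_0},\dots,\pi_n$ lie in $B(p,8R)\cap\{F>\ell\}$. Hence $V$ contains $q_n$, which is within $2r_n$ of $K$. As $n$ is arbitrary, $\overline V$ meets $K$.
\end{proof}

\subsection{Proof of Theorem \ref{th:cross}}

\begin{proof}
Consider $m$ continua as in the statement. By (T1), each contains a subcontinuum of $B(z,2r)$ with diameter at least $r/3$. For some $i$, the $i$th projection of that subcontinuum has length at least $(r/3)^{1/H_i}$. For $i=1,2$, divide the $i$th side of $B(z,2r)$ into a bounded number of equal intervals of length at most $\frac12(r/3)^{1/H_i}$. The projection just mentioned contains one of these intervals.

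By the pigeonhole principle and (T1), we obtain a closed strip $\Sigma$ over one such interval, and disjoint continua
\[
K_1,\dots,K_{m'}\subset\Sigma\cap B(z,2r)\cap\{F=\ell\},\qquad m\lesssim m',
\]
each of which meets both edges of $\Sigma$.

Choose $y_j\in K_j$ on the middle line of $\Sigma$. There is $c\in(0,1/3)$, depending only on $H_1,H_2$, such that $B(y_j,3cr)\subset\Sigma$. By (T1), $K_j\cap B(y_j,cr)$ contains a continuum of diameter at least $cr$. Apply Theorem \ref{th:access} to it, with $\varepsilon'=\varepsilon/(3Q)$ and a rectangle slightly larger than $J$. We get a connected set $V_j\subset B(y_j,2cr)\cap\{F>\ell\}$ whose closure meets $K_j$, and a point $p_j\in V_j$ with $F(p_j)\ge\ell+(cr)^{1+\varepsilon'}$. By H\"older continuity, for small $r$,
\[
B_j:=B(p_j,r^{1+2\varepsilon'})\subset\Sigma\cap B(z,3r)\cap\{F>\ell\}.
\]

No point belongs to three of the balls $B_j$. Indeed, the union of three such balls and of the corresponding sets $V_j$ would be a connected subset of $\Sigma\cap\{F>\ell\}$ whose closure meets three of the $K_j$. None of those three could then separate the other two in $\Sigma$, contrary to Lemma \ref{lem:three}. Comparing areas gives $m'\lesssim r^{-2Q\varepsilon'}$. Hence $m\le r^{-\varepsilon}$ for small $r$.
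\end{proof}

\subsection{Proof of Theorem \ref{th:structure}}

\begin{proof}
Write $Z=\{F=\ell\}$. We begin with an observation. Let $S\subset Z$ be connected, closed in $U$, and not a single point. Let $z\in S$, and let $B=B(z,s)\subset U$ be so small that $S\not\subset B$. By (T1), each component of $S\cap B$ that meets $B(z,s/2)$ has diameter at least $s/2$. By Theorem \ref{th:cross} and a finite covering, there are finitely many such components. They are closed, and therefore
\begin{equation}\label{nbhd}
\text{the component $S_B$ of $z$ in $S\cap B$ is a neighborhood of $z$ in $S$.}
\end{equation}

(1) This follows from \eqref{nbhd} and (T2).

(2) If $F-\ell$ takes both signs on $J$, then by (T3) some component of $Z\cap J$ separates $J$. It is not a single point, so it contains an arc by (1). Next let $\mathcal D$ be a bubble at level $\ell$ with compact closure in $U$. Its boundary is a compact subset of $Z$ that separates a point of $\mathcal D$ from a distant point. By (1) and both parts of (T3), some Jordan curve in $\partial\mathcal D$ separates these points. The connected set $\mathcal D$ misses this curve, so it lies inside it.

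(3) By (T4), only countably many contours contain a triod. Let $S$ be a contour that contains no triod and is not a point, and let $z\in S$. The set $S_B$ in \eqref{nbhd} is a component of $Z\cap B$ and meets $\partial B$. By (1) and (T2), it is an arc or a Jordan curve.

Suppose that $S_B$ is an arc with endpoint $z$. Some homeomorphism of the plane maps this arc to a segment. Hence $z$ has an open neighborhood $N\subset B$ such that $N\setminus S_B$ is connected. Apply Theorem \ref{th:access} to $F$ and to $-F$, with $K$ a short subarc at $z$. We obtain connected sets $V^+\subset N\cap\{F>\ell\}$ and $V^-\subset N\cap\{F<\ell\}$ whose closures meet $S_B$. By (T3), some component $S'$ of $Z\cap B$ separates $V^+$ from $V^-$ in $B$. We cannot have $S'=S_B$, because $N\setminus S_B$ is connected. We cannot have $S'\ne S_B$ either, because $V^+\cup S_B\cup V^-$ is connected. This is a contradiction.

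It follows that every point of $S$ has a neighborhood in $S$ homeomorphic to $\R$. Thus $S$ is a connected one-dimensional manifold without boundary, and so it is regular.

(4) Fix a parametrization of $\Gamma$ by $[0,1]$ and a partition of $[0,1]$. The resulting subarcs fall into at most three families of pairwise disjoint arcs. Cover $\Gamma$ by $\lesssim r^{-D-\varepsilon}$ balls of radius $r$. By Theorem \ref{th:cross}, the number of subarcs with diameter at least $r$ is $\lesssim r^{-D-2\varepsilon}$, uniformly in the partition. Summing over dyadic $r$ shows that $\Gamma$ has finite $p$-variation in the metric $\rho$ for every $p>D$. Note that $D\ge1$.

Let $v(t)$ be the $p$th power of the $p$-variation on $[0,t]$. The function $v$ is continuous, and $\rho(\Gamma(s),\Gamma(t))^p\le v(t)-v(s)$ for $s<t$; see \cite[Ch.~5]{FV}. Taking $t+v(t)$ as the new parameter gives a $(1/p)$-H\"older parametrization.
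\end{proof}

\subsection{Proof of Corollary \ref{cor:fixed}}

\begin{proof}
Let $B$ be a ball on which (A2) applies. Let $\mathcal T$ be the set of $f\in C(B)$ whose zero set contains a triod. This is the projection of a Borel set of pairs consisting of a function and an embedding of the letter Y. So $\mathcal T$ is analytic, and hence universally measurable.

By (T4), for each sample function there are at most countably many $\ell'$ with $X|_B-\ell'\in\mathcal T$. By Fubini's theorem, $\P\{X|_B-\ell'\in\mathcal T\}=0$ for some $\ell'$. By (A2) with constant $\phi$, the laws of $X|_B-\ell'$ and $X|_B-\ell$ are equivalent. Hence $\P\{X|_B-\ell\in\mathcal T\}=0$.

The interiors of countably many such balls cover $O$, and every triod contains arbitrarily small triods at its branch point. Thus a.s.\ $\{X=\ell\}$ contains no triod. The proof of Theorem \ref{th:structure}(3) then shows that all its contours are regular.

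Condition (A2) with $\phi=1$ and $r=r_I$ shows that the variance of $X$ is bounded below on $I$. Take an $r_n$-net of $I$ with $\lesssim r_n^{-Q}$ points. The expected number of its points at which $|X-\ell|\le r_n^{1-\varepsilon}$ is $\lesssim r_n^{1-Q-\varepsilon}$. By Markov's inequality and the Borel--Cantelli lemma, this number is a.s.\ at most $r_n^{1-Q-2\varepsilon}$ for large $n$. By H\"older continuity, the $r_n$-balls around these points cover $I\cap\{X=\ell\}$ for large $n$. Hence $D\le Q-1$.

Finally, let $O$ be homeomorphic to $\R^2$, and suppose that distinct upward bubbles $\mathcal D_1,\mathcal D_2$ share a boundary point $z\in O$. By (T3), some contour $S$ separates them, and $S$ must contain $z$. Since $S$ is regular and is not a point, $O\setminus S$ has exactly two components. Theorem \ref{th:access} for $-X$ gives a downward bubble $\mathcal D_3$ whose closure meets $S$. It lies on the same side of $S$ as one of the two upward bubbles, say $\mathcal D_1$. By (T3), a contour other than $S$ must then separate $\mathcal D_1$ from $\mathcal D_3$. This is impossible, since $\mathcal D_1\cup S\cup\mathcal D_3$ is connected.
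\end{proof}

\subsection{Proof of Theorem \ref{th:sheet}}

\begin{proof}
For $W$ we have $Q=4$, and $\rho^2$ is comparable to the Euclidean distance. Assertions (1)--(3) therefore follow from Lemma \ref{lem:test}, Corollary \ref{cor:fixed} and Theorem \ref{th:structure}(4).

It remains to find a Jordan curve at every level. For an integer $k\ge1$, let $E_k$ be the event that $W(2,2)>k$ and $W<-k$ on the boundary of $[1,3]^2$. With positive probability $|W|<1$ on $[1,3]^2$, and the Cameron--Martin space of $W$ contains $C_c^\infty((0,\infty)^2)$. Hence $\P(E_k)>0$.

The map $(TW)(s,t)=W(2s,t/2)$ preserves the law of $W$. It is mixing, because $W$ is Gaussian and
\[
\E[W(s,t)\,(T^nW)(s',t')]=\min(s,2^ns')\min(t,2^{-n}t')\longrightarrow0.
\]
So a.s., for every $k$, some $T^nW$ satisfies the conditions defining $E_k$. On this event, $W$ has an upward bubble with compact closure in $(0,\infty)^2$ at every level. Apply Theorem \ref{th:structure}(2).
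\end{proof}

\section{Proofs for nonlinear SPDEs and the open KPZ equation}\label{s:spde}

We use the following result of Hu and Lee \cite[Proposition 4.10 and Lemma 2.3]{HL}. Let $w$ be the field (H) with the same noise and boundary condition as $u$. There is $\zeta>1$ such that, for all $0<t_0<t_1$,
\begin{equation}\label{HL}
\sup_{\substack{y,z\in[t_0,t_1]\times[0,L]\\ y\ne z}}\frac{|u(y)-u(z)-\sigma(u(z))(w(y)-w(z))|}{\rho(y,z)^\zeta}<\infty\qquad\text{a.s.}
\end{equation}
The cited proposition gives this bound with the increment of the heat flow of $u_0$ subtracted in the numerator. The cited lemma shows that this increment is $O(\rho(y,z)^2)$.

\begin{proof}[Proof of Theorem \ref{th:spde}]
The field $w$ satisfies Assumption \ref{A} by Lemma \ref{lem:test}. By continuity, $|\sigma(u)|$ is bounded above and away from zero on each compact rectangle in $U=\{z\in O:\sigma(u(z))\ne0\}$. Hence \eqref{HL} shows that a.s.\ $u|_U$ is tangent to $w$, with $a=\sigma(u)$. Theorems \ref{th:access}--\ref{th:structure} hold simultaneously for all open sets and all tangent functions, so they apply to the random pair $(U,u|_U)$.

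In the KPZ case, $u$ is a.s.\ strictly positive; see \cite[Proposition 2.7]{CS} and \cite[Proposition 4.2]{Parekh}. On a compact rectangle, Taylor's formula and \eqref{HL} give
\begin{align*}
h(y)-h(z)&=\frac{u(y)-u(z)}{u(z)}+O\big(|u(y)-u(z)|^2\big)\\
&=w(y)-w(z)+O\big(\rho(y,z)^{\min(\zeta,3/2)}\big).
\end{align*}
Thus $h$ is tangent to $w$ on $(0,\infty)\times(0,1)$, and the same theorems apply.
\end{proof}

\end{document}
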